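\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\charac}{char}
\DeclareMathOperator{\coker}{coker}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
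\newtheorem{defn}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newtheorem{example}[equation]{Example}

\title[Runge pairs and Artin--Grothendieck vanishing]{Runge Pairs and Artin--Grothendieck Vanishing on Holomorphically Convex Non-Archimedean Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a good, holomorphically convex Berkovich space over an algebraically closed field, and let $q$ be the largest dimension of a common level set of its global functions. We prove that the cohomology of a weakly constructible torsion \'etale sheaf on $X$, relative to any holomorphically convex compact subset, vanishes above degree $\dim X+q$. The one exception is $p$-torsion in mixed characteristic, where the bound is larger by $1$. Both bounds are sharp. This extends the vanishing theorem of Gabber and Zavyalov from affinoids to Runge pairs, to Stein spaces, and to all compact good spaces. The proof shows that vanishing for Weierstrass pairs is local in the Berkovich topology, and that direct images lose at most the fiber dimension.
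\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Artin--Grothendieck vanishing beyond affinoids}

An affine variety over a separably closed field has no torsion \'etale cohomology above its dimension \cite[Exp.~XIV, Cor.~3.2]{SGA4}. Fix an algebraically closed non-archimedean field $C$. After work of Berkovich \cite{Ber96}, Hansen \cite{Han}, and Bhatt--Mathew \cite{BM}, the analogue for affinoids over $C$ was obtained by Gabber and Zavyalov:

\begin{thm}[{\cite[Th.~3.1 and Th.~4.4]{GZ}}]\label{thm:GZ}
Let $A$ be a $C$-affinoid algebra and $\F$ a torsion \'etale sheaf on $\Spec A$. The cohomology of $\F$, and that of its pullback to the affinoid space $\cM(A)$, vanishes in degrees $>\dim A$.
\end{thm}

Complex geometry offers a good deal more. Vanishing holds on every Stein space, it holds relative to holomorphically convex compact subsets, and it allows stalks of infinite rank; see \cite{AF,AN} and the account in \cite{Ben}. It also survives, with a shift, when functions fail to separate points \cite{Ham,GM}. All of this is proved by Morse theory.

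\begin{question}\label{question}
Which of these statements hold over $C$?
\end{question}

Our answer requires two definitions. All analytic spaces in this paper are Berkovich spaces which are Hausdorff and \emph{good}: every point has a strictly affinoid neighborhood.

\begin{defn}\label{defn:convex}
The \emph{hull} of a compact subset $Z$ of an analytic space $X$ is
\[
\widehat Z=\big\{x\in X \ :\ |h(x)|\le \sup\nolimits_Z|h| \text{ for all } h\in\cO(X)\big\},\qquad \widehat\varnothing=\varnothing.
\]
We call $X$ \emph{holomorphically convex} if it is countable at infinity and all hulls are compact. For $x\in X(C)$, let $L_x$ be the common zero locus of all $h\in\cO(X)$ with $h(x)=0$, and put
\[
q(X)=\sup_{x\in X(C)}\dim L_x .
\]
We call $X$ \emph{Stein} if it is holomorphically convex and $q(X)\le 0$.
\end{defn}

Every compact analytic space is holomorphically convex. Affinoids are Stein, and so are Kiehl's quasi-Stein spaces and, more generally, the good spaces satisfying the equivalent conditions of Maculan--Poineau \cite{MP}. We make no assumption on coherent cohomology.

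\begin{defn}\label{defn:wc}
A torsion \'etale sheaf on an affinoid $U$ is \emph{stratified} if there are Zariski-closed subsets $\varnothing=T_0\subset\dots\subset T_s=U$ such that it is locally constant on each $T_j\sm T_{j-1}$. Its stalks may be infinite. A torsion \'etale sheaf on an analytic space is \emph{weakly constructible} if every point has an affinoid neighborhood on which it is a filtered colimit of stratified sheaves.
\end{defn}

This class contains the sheaves of Theorem~\ref{thm:GZ}, all Zariski-constructible sheaves, and all locally constant torsion sheaves.

\begin{thm}[Vanishing on holomorphically convex spaces; \S\ref{sec:proof}]\label{thm:main}
Let $X$ be a holomorphically convex analytic space of dimension $d$, and put $q=q(X)$. Let $Z\subset X$ be a compact subset with $\widehat Z=Z$, possibly empty, and let $\F$ be a weakly constructible sheaf on $X$. Then
\[
\rH^i(X,Z;\F)=0
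\]
in each of the following situations:
\begin{enumerate}
\item $i>d+q$, and either $C$ has equal characteristic, or $C$ has mixed characteristic $(0,p)$ and $\F$ has no $p$-torsion;
\item $i>d+q+1$;
\item $i>q+1$, $\charac C=p>0$, and $\F$ is $p$-power torsion.
\end{enumerate}
\end{thm}

The closest earlier results known to us are the following. The first three have $q=0$ and $Z=\varnothing$.
\begin{enumerate}
\item[(a)] Theorem~\ref{thm:GZ} treats affinoids and sheaves that come from $\Spec A$. Its case of lisse sheaves is an input to our proof.
\item[(b)] Hansen \cite[Conj.~1.2]{Han} conjectured vanishing for Zariski-constructible sheaves on affinoids, with torsion invertible in $\cO_C$. In characteristic $0$ this is covered by (a). In characteristic $p$, \cite[Th.~4.10]{GZ} gives it in degree $2d$. The conjecture is a special case of Theorem~\ref{thm:main}(1).
\item[(c)] Hansen \cite[\S3]{Han} and Zhou \cite[\S4]{Zho} pass from affinoids to increasing unions of affinoids, for Zariski-constructible sheaves in characteristic $0$.
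\item[(d)] For $q=0$, the complex counterpart of Theorem~\ref{thm:main}(1) is \cite[Prop.~2.2]{Ben}. The shift by $q$ parallels the theorems of Hamm \cite{Ham} and Goresky--MacPherson \cite{GM}.
\end{enumerate}

Even when $q=0$, the space $X$ need not be an increasing union of affinoids (Example~\ref{ex:liu}). Even when $X$ is affinoid, the relative statement strengthens Theorem~\ref{thm:GZ} by giving information in the critical degree:

\begin{cor}[Runge theorem for affinoid algebras; \S\ref{sec:wc}]\label{cor:algebras}
Let $A\to B$ be a homomorphism of $C$-affinoid algebras with dense image, and let $d=\dim A$. Let $\F$ be a torsion \'etale sheaf on $\Spec A$, without $p$-torsion if $C$ has mixed characteristic $(0,p)$. Then $\rH^d(\Spec A,\F)\to\rH^d(\Spec B,\F)$ is surjective.
\end{cor}

For finite coefficients we can also treat open Runge pairs, as well as spaces that are Stein only locally over a Stein base.

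\begin{cor}[\S\ref{sec:finite}]\label{cor:finite}
Let $X$ be an analytic space of dimension $d$, and let $\cL$ be a lisse sheaf of $\Z/n\Z$-modules on $X$, where $n$ is invertible in $\cO_C$.
\begin{enumerate}
\item Suppose that $X$ is Stein and that $X'\subset X$ is a Stein open subset such that $\cO(X)$ is dense in $\cO(X')$ for uniform convergence on compact subsets. Then $\rH^d(X,\cL)\to\rH^d(X',\cL)$ is surjective.
\item Suppose that $f\colon X\to Y$ is a morphism to a Stein space and that every point of $Y$ has an affinoid neighborhood with Stein preimage. Then $\rH^i(X,\cL)=0$ for $i>d$.
\end{enumerate}
\end{cor}

Part (1) answers the non-archimedean analogue of a question of Scholze \cite{Sch}; for the complex case see \cite{Ben}. Part (2) applies to locally Stein open subsets of Stein spaces, and to locally trivial bundles with Stein base and fiber.

Appendix~\ref{app} shows that the bound in Theorem~\ref{thm:main}(1) is attained for all $0\le q\le d$, that the bound in (2) is attained for all $0\le q<d$, and that goodness cannot be dropped. It also shows that the extra degree in (2) occurs for a stratified sheaf on the closed disc, with $Z=\varnothing$. So the mixed characteristic $p$-torsion case of Theorem~\ref{thm:GZ} extends with the bound $d$ neither to pairs nor to infinite stalks.

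We leave two questions open. We do not treat the cohomologically Stein spaces of \cite{Liu,MP} when they are not good. In mixed characteristic, we do not know whether $\rH^{d+1}(X,\FF_p)$ can be non-zero for a compact Stein space $X$.

\subsection{Runge complexes}

Our substitute for Morse theory is the following notion.

\begin{defn}\label{defn:runge}
For $g=(g_1,\dots,g_n)\in\cO(X)^n$, write $X\{g\}=\{|g_1|\le1,\dots,|g_n|\le 1\}$. A \emph{Weierstrass pair} $(U,V)$ in $X$ consists of an affinoid domain $U$ and a domain $V=U\{g\}$ with $g\in\cO(U)^n$; the case $V=\varnothing$ is included. A complex $K\in D^+(|X|)$ of abelian sheaves on the topological space of $X$ is \emph{$e$-Runge} if
\[
\rH^i_c(U\sm V,K)=0\quad\text{for all } i>e \text{ and all Weierstrass pairs }(U,V).
\]
\end{defn}

\begin{thm}[Theorems~\ref{thm:local} and~\ref{thm:image}]\label{thm:intro-runge}
Being $e$-Runge is a local property on $|X|$. If $X$ is compact, $K$ is $e$-Runge, and $f\colon X\to Y$ is a morphism to an affinoid with fibers of dimension $\le q$, then $\rR f_*K$ is $(e+q)$-Runge.
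\end{thm}

The first assertion is proved by adapting the bumping method of Andreotti--Grauert \cite{AG}. For the second, we cut $X$ along walls $|h|=r$ in general position, so that at most $q$ of them meet near a given fiber. We then need to know that lisse sheaves are Runge. Theorem~\ref{thm:GZ} gives this up to a loss of one degree, which we remove using the function $g(x)g(y)$ on $U\times U$. The idea of removing one degree by the K\"unneth formula is taken from the proof of \cite[Th.~7.3]{BM}.

\subsection{Conventions}

The field $C$ is complete and non-trivially valued, so $\Gamma=|C^\times|$ is dense in $\mathbf R_{>0}$. Affinoid means strictly affinoid. Neighborhoods and interiors are topological. We write $\DD$ for the closed unit disc and $\TT=\{|z|=1\}\subset\DD$.

We use the \'etale topology of \cite{Ber93}. For the sheaves considered in \cite{Han,GZ}, which are overconvergent, it gives the same cohomology as the adic one \cite[Th.~8.3.5]{Hub}. \emph{Lisse} means locally constant with finite stalks. Lisse sheaves on $\cM(A)$ come from $\Spec A$ \cite[Lem.~4.3]{GZ}. The \emph{affinoid comparison theorem} \cite[Th.~1.9]{Han} says that a torsion sheaf on $\Spec A$ has the same cohomology as its pullback to $\cM(A)$.

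Let $\pi\colon X_{\text{\'et}}\to|X|$ be the projection. The stalk of $\rR^i\pi_*\F$ at $x$ is the Galois cohomology of the field $\mathcal H(x)$ with values in $\F_x$ \cite[Prop.~4.2.4]{Ber93}. Hence $\rR^i\pi_*$ commutes with filtered colimits, and with restriction to analytic domains and closed analytic subspaces. For a locally closed subset $S\subset |X|$, the groups $\rH^i(S,\F)$ and $\rH^i_c(S,\F)$ are those of $(\rR\pi_*\F)|_S$; for an analytic domain they are the usual ones. Relative cohomology $\rR\Gamma(X,Z;\F)$ is the fiber of $\rR\Gamma(X,\F)\to\rR\Gamma(Z,\F)$. We call $\F$ \emph{$e$-Runge} if $\rR\pi_*\F$ is.

\section{Runge complexes}

In this section $X$ is an analytic space, $K\in D^+(|X|)$, and $e$ is an integer. We prove Theorem~\ref{thm:intro-runge}. The \'etale topology plays no role here. We often use that $\rH^i_c$ commutes with increasing unions of open subsets.

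\subsection{First properties}

For a locally closed subset $S\subset|X|$, let $K_S$ denote the extension by zero of $K|_S$. The $e$-Runge condition is stable under extensions and under restriction to good analytic domains. It suffices to test it on pairs defined by a single function. Indeed, $U\sm U\{g_1,\dots,g_n\}$ is filtered by the sets $U\{g_1,\dots,g_{j-1}\}\sm U\{g_1,\dots,g_j\}$.

\begin{lemma}\label{lem:cut}
Let $h\in\cO(X)$ and $r\in\Gamma$. If $K$ is $e$-Runge, then $K_{\{|h|\le r\}}$ is $e$-Runge and $K_{\{|h|>r\}}$ is $(e+1)$-Runge.
\end{lemma}
\begin{proof}
The intersection of a Weierstrass pair with $\{|h|\le r\}$ is a Weierstrass pair. This gives the first claim. The second follows from the exact triangle $K_{\{|h|>r\}}\to K\to K_{\{|h|\le r\}}$.
\end{proof}

Cutting along a Zariski-closed subset, by contrast, loses nothing.

\begin{lemma}\label{lem:zariski}
Let $T\subset X$ be a closed analytic subspace. If $K|_T$ and $K|_{X\sm T}$ are $e$-Runge, then so is $K$.
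\end{lemma}
\begin{proof}
Let $U$ be an affinoid domain, $g\in\cO(U)$, and $\Omega=\{|g|>1\}\subset U$. Fix $i>e$. We have $\rH^i_c(\Omega\cap T,K)=0$ by assumption, so we must show that $\rH^i_c(\Omega\sm T,K)=0$.

Choose equations $h_1,\dots,h_s$ for $T\cap U$ with $|h_j|\le1$ on $U$. Then $\Omega\sm T$ is the increasing union of the open sets $\Omega_m=\{\max_j|g^mh_j|>1\}$ for $m\geq 1$. The set $\Omega_m$ is filtered by the sets $U_j\sm U_j\{g^mh_j\}$, where
\[
U_j=\big\{|g^mh_1|\le1,\ \dots,\ |g^mh_{j-1}|\le1,\ |g^mh_j|\ge1\big\}.
\]
Each $U_j$ is an affinoid domain in $X\sm T$. Hence $\rH^i_c(\Omega_m,K)=0$ for all $m$.
\end{proof}

\subsection{Locality}

Let $U$ be an affinoid. By the definition of its topology and the density of $\Gamma$, every neighborhood of a point $x\in U$ contains one of the form
\begin{equation}\label{eqn:nbhd}
\big\{|a_i|\le1\le|b_j| \text{ for all } i,j\big\},\qquad |a_i(x)|<1<|b_j(x)|,
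\end{equation}
with finitely many $a_i,b_j\in\cO(U)$. Let $\cP(U)$ be the set of functions $\max(|g_1|,\dots,|g_n|)$ with $g_j\in\cO(U)$. It contains $\Gamma$ and is closed under products and maxima. The Weierstrass domains of $U$ are the sets $\{\varphi\le1\}$ with $\varphi\in\cP(U)$.

\begin{lemma}[Bumps]\label{lem:bump}
Suppose given a neighborhood $W_x\subset U$ of each $x\in U$. There are points $x_1,\dots,x_N$, a number $c>1$ in $\Gamma$, and nowhere vanishing functions
\[
1\ge\theta_0\ge\theta_1\ge\dots\ge\theta_N
\]
in $\cP(U)$ such that $\theta_0\ge c\,\theta_N$, and $\theta_{k-1}=\theta_k$ outside $W_{x_k}$ for each $k$.
\end{lemma}
\begin{proof}
For $x\in U$, choose a neighborhood \eqref{eqn:nbhd} inside $W_x$. Put $b=\prod_jb_j$ and choose $\epsilon\in\Gamma$ with $\epsilon<|b(x)|$. Define
\[
v_x=\max\Big(\epsilon,\ \max_i|a_ib|,\ \max_j\prod_{j'\ne j}|b_{j'}|\Big),\qquad u_x=\max(v_x,|b|).
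\]
These functions lie in $\cP(U)$ and satisfy $u_x\ge v_x>0$. The open set $\{u_x>v_x\}$ contains $x$. On it we have $|a_i|<1<|b_j|$, so it is contained in $W_x$. Choose $x_1,\dots,x_N$ so that the corresponding open sets cover $U$, and put
\[
\theta_k=\prod_{j\le k}v_{x_j}\prod_{j>k}u_{x_j}.
\]
The continuous function $\theta_0/\theta_N$ is everywhere $>1$, hence bounded below by some $c>1$ in $\Gamma$. Multiplying all $\theta_k$ by a small element of $\Gamma$ gives $\theta_0\le1$.
\end{proof}

We use the following consequence of Temkin's reduction of germs \cite[\S2]{Tem}. If $U\subset X$ is an affinoid domain and $x\in U$, then near $x$ the domain $U$ is given by finitely many inequalities $|h_j|\le1$ with $h_j\in\cO_{X,x}$. Indeed, the germ of an analytic domain is determined by its reduction. The reduction of an affinoid germ is the set of valuation rings of $\widetilde{\mathcal H(x)}$ over $\widetilde C$ that contain finitely many given elements, and these elements lift to $\cO_{X,x}$.

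\begin{thm}[Locality]\label{thm:local}
Suppose that each point of $X$ has an affinoid neighborhood $W$ such that $\rH^i_c(U\sm V,K)=0$ for all $i>e$ and all Weierstrass pairs $(U,V)$ with $U$ a rational domain in $W$. Then $K$ is $e$-Runge.
\end{thm}
\begin{proof}
Fix an affinoid domain $U\subset X$ and $i>e$. For $\varphi\in\cP(U)$ put $M(\varphi)=\rH^i_c(\{\varphi>1\},K)$. We must show that $M(\varphi)=0$. An inequality $\varphi'\le\varphi$ gives a map $M(\varphi')\to M(\varphi)$.

By the fact just recalled, each $x\in U$ has a neighborhood $W_x$ in $U$ which is a rational domain in an affinoid $W$ as in the hypothesis.

\emph{Step 1. If $\varphi'\le\varphi$ agree outside some $W_x$, then $M(\varphi')\to M(\varphi)$ is surjective.} The cokernel embeds in $\rH^i_c(\{\varphi'\le1<\varphi\},K)$. The set $\{\varphi'\le1<\varphi\}$ lies in $W_x$. It therefore equals $U'\sm V'$, where
\[
U'=W_x\cap\{\varphi'\le1\},\qquad V'=U'\cap\{\varphi\le1\}.
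\]
This is a Weierstrass pair with $U'$ rational in $W$, so the cokernel vanishes.

\emph{Step 2. With $\theta_k$ and $c$ as in Lemma~\ref{lem:bump}, we have $M(\psi\theta_0)=0$ for all $\psi\in\cP(U)$.} By Step 1, each map $M(\psi\theta_k)\to M(\psi\theta_{k-1})$ is surjective. Their composite factors through $M(c^{-1}\psi\theta_0)$, so $M(c^{-1}\psi\theta_0)\to M(\psi\theta_0)$ is surjective. This holds for every $\psi$. Hence $M(\psi\theta_0)$ is a quotient of $M(c^{-n}\psi\theta_0)$ for every $n$. For large $n$ the set $\{c^{-n}\psi\theta_0>1\}$ is empty.

\emph{End of proof.} Since $0<\theta_0\le1$, the set $\{\varphi>1\}$ is the increasing union of the sets $\{\varphi^m\theta_0>1\}$. Thus $M(\varphi)=\varinjlim_m M(\varphi^m\theta_0)=0$.
\end{proof}

\subsection{Direct images}

The general position argument rests on a theorem of Berkovich and Ducros \cite[Th.~3.2]{Duc12}. Let $S$ be a compact analytic space of dimension $\le q$ over any non-archimedean field, not necessarily good, and let $h_1,\dots,h_n$ be invertible functions on $S$. Then the image of $(\log|h_1|,\dots,\log|h_n|)\colon S\to\mathbf R^n$ is a finite union of compact polytopes of dimension $\le q$.

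\begin{thm}[Direct images]\label{thm:image}
Let $f\colon X\to Y$ be a morphism from a compact analytic space to an affinoid, all of whose fibers have dimension $\le q$. If $K$ is $e$-Runge, then $\rR f_*K\in D^+(|Y|)$ is $(e+q)$-Runge.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:local}, it is enough to prove this on an affinoid neighborhood of a given point $y\in Y$.

\emph{Step 1. We cover $X$ by affinoid domains with movable walls.} Let $x\in X$. In an affinoid neighborhood $P'$ of $x$, choose a neighborhood \eqref{eqn:nbhd} which lies in the interior of $P'$ in $X$. Put $P=\{|b_j|\ge\epsilon\text{ for all }j\}\subset P'$ for some $\epsilon<1$ in $\Gamma$. Then \eqref{eqn:nbhd} is the Weierstrass domain of $P$ defined by the functions $a_i$ and $b_j^{-1}$. It lies in the interior of $P$, and these functions have absolute value $<1$ at $x$.

By compactness we obtain affinoid domains $P_1,\dots,P_N$, a finite set $I=\bigsqcup_kI_k$, functions $h_\alpha\in\cO(P_k)$ for $\alpha\in I_k$, and $\rho<1$ in $\Gamma$ with the following property. For every family $(r_\alpha)_{\alpha\in I}$ in $\Gamma\cap(\rho,1)$, the affinoid domains
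\[
B_k=\{x\in P_k\ :\ |h_\alpha(x)|\le r_\alpha\text{ for all }\alpha\in I_k\}
\]
cover $X$, and $B_k$ lies in the interior of $P_k$. For $\alpha\in I_k$, we call the compact set $\{x\in P_k:|h_\alpha(x)|=r_\alpha\}$ the \emph{wall} of index $\alpha$.

\emph{Step 2. We choose the $r_\alpha$ so that at most $q$ walls meet near the fiber $X_y$.} Let $J\subset I$ have $q+1$ elements. Consider the points of $X_y$ at which all $h_\alpha$ with $\alpha\in J$ are defined and satisfy $|h_\alpha|\ge\rho$. They form a compact $\mathcal H(y)$-analytic space of dimension $\le q$. Its image under $(|h_\alpha|)_{\alpha\in J}$ is therefore closed and nowhere dense in $\mathbf R_{>0}^J$.

There are finitely many $J$, and $\Gamma$ is dense. So we can choose the $r_\alpha$ such that, for every $J$, the tuple $(r_\alpha)_{\alpha\in J}$ is outside this image. Let $X^\circ\subset X$ be the open set of points that lie on at most $q$ walls. Then $X_y\subset X^\circ$. As $X$ is compact, there is an affinoid neighborhood $W$ of $y$ with $f^{-1}(W)\subset X^\circ$.

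\emph{Step 3. Put $S_k=B_k\sm(B_1\cup\dots\cup B_{k-1})$. We show that $K_{S_k}$ is $(e+q)$-Runge on $X^\circ$.} By Theorem~\ref{thm:local}, we may work on a small affinoid neighborhood $N_x$ of a point $x\in X^\circ$. Let $J_x$ be the set of indices $\alpha\in I_j$, over all $j$ with $x\in B_j$, whose wall passes through $x$. It has at most $q$ elements. We take $N_x$ so small that:
\begin{itemize}
\item if $x\notin B_j$, then $N_x\cap B_j=\varnothing$;
\item if $x\in B_j$, then $N_x\subset P_j$, and $|h_\alpha|<r_\alpha$ on $N_x$ for all $\alpha\in I_j\sm J_x$.
\end{itemize}
Divide $N_x$ into cells by imposing, for each $\alpha\in J_x$, one of the conditions $|h_\alpha|\le r_\alpha$ and $|h_\alpha|>r_\alpha$. Each $B_j\cap N_x$ is a union of cells, hence so is $S_k\cap N_x$. It follows that $K_{S_k}|_{N_x}$ is a successive extension of complexes $K_E$, where $E$ is a cell. At most $q$ applications of Lemma~\ref{lem:cut} show that each $K_E$ is $(e+q)$-Runge on $N_x$.

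\emph{End of proof.} Let $(U,V)$ be a Weierstrass pair in $W$, and let $i>e+q$. Topological proper base change gives
\[
\rH^i_c(U\sm V,\rR f_*K)=\rH^i_c\big(f^{-1}(U\sm V),K\big).
\]
The complex $K$ is a successive extension of the $K_{S_k}$, and $K_{S_k}$ is supported on the closed set $B_k$. So it suffices to show that
\[
\rH^i_c\big(B_k\cap f^{-1}(U\sm V),K_{S_k}\big)=0.
\]
This holds by Step 3, because $(B_k\times_YU,\,B_k\times_YV)$ is a Weierstrass pair in $X^\circ$.
\end{proof}

\section{Artin--Grothendieck vanishing for Weierstrass pairs}

In this section $\ell$ is a prime and $d\ge0$ is an integer. We put
\[
e_\ell(d)=\begin{cases}
d&\text{if $\ell$ is invertible in $\cO_C$},\\
d+1&\text{if $C$ has mixed characteristic $(0,\ell)$},\\
\min(d,1)&\text{if $\charac C=\ell$}.
\end{cases}
\]
Our aim is the following statement.

\begin{thm}[Vanishing for Weierstrass pairs]\label{thm:pairs}
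On an analytic space of dimension $\le d$, every weakly constructible $\ell$-power torsion sheaf is $e_\ell(d)$-Runge.
\end{thm}

\subsection{Lisse sheaves}

\begin{proposition}\label{prop:lisse}
Let $U$ be an affinoid of dimension $\le d$, let $g\in\cO(U)$, and let $\cL$ be a lisse sheaf of $\FF_\ell$-vector spaces on $U$. Then $\rH^i_c(\{|g|>1\},\cL)=0$ for $i>e_\ell(d)$.
\end{proposition}
\begin{proof}
Theorem~\ref{thm:GZ}, applied to $U$ and to $U\{g\}$, shows that
\begin{equation}\label{eqn:weak}
\rH^i_c(\{|g|>1\},\cL)=0\quad\text{for } i>\dim U+1.
\end{equation}
This settles the case of mixed characteristic $(0,\ell)$.

\emph{The case where $\ell$ is invertible in $\cO_C$.} For $1\le a<b$ with $b\in\Gamma\cup\{\infty\}$, write
\[
U_{a,b}=\{a<|g|\le b\},\qquad M_{a,b}=\rH^{d+1}_c(U_{a,b},\cL).
\]
Suppose that there is a non-zero linear form $\lambda$ on $M_{1,\infty}$. Let $t$ be the supremum of those $s\ge1$ for which $\lambda$ is non-zero on the image of $M_{s,\infty}$. Since $M_{1,\infty}=\varinjlim_{s>1}M_{s,\infty}$ and $g$ is bounded, we have $1<t<\infty$. Choose $a,b\in\Gamma$ with
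\[
1<a<t<b\le a^2 .
\]
Consider the commutative diagram with exact rows
\[
\begin{array}{ccccc}
M_{b,\infty}&\longrightarrow&M_{a,\infty}&\longrightarrow&M_{a,b}\\
\big\|&&\big\downarrow&&\big\downarrow\\
M_{b,\infty}&\longrightarrow&M_{1,\infty}&\longrightarrow&M_{1,b}.
\end{array}
\]
The form $\lambda$ kills the image of $M_{b,\infty}$ but not the image of $M_{a,\infty}$. Hence $M_{a,b}\to M_{1,b}$ is non-zero, and so is its tensor square over $\FF_\ell$.

Because $\ell$ is invertible in $\cO_C$, the K\"unneth formula \cite[Cor.~7.7.3]{Ber93} gives
\[
\rH^*_c(S\times S,\cL\boxtimes\cL)=\rH^*_c(S,\cL)\otimes_{\FF_\ell}\rH^*_c(S,\cL)
\]
for every analytic domain $S\subset U$, compatibly with open immersions. Therefore the map
\begin{equation}\label{eqn:square}
\rH^{2d+2}_c(U_{a,b}\times U_{a,b},\cL\boxtimes\cL)\longrightarrow\rH^{2d+2}_c(U_{1,b}\times U_{1,b},\cL\boxtimes\cL)
\end{equation}
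is non-zero.

Let $U'$ be the product of two copies of $\{|g|\le b\}$, an affinoid of dimension $\le2d$. Let $g_1,g_2\in\cO(U')$ be the two pullbacks of $g$, and put $\Omega=\{|g_1g_2|>a^2\}\subset U'$. On $\Omega$ we have $|g_j|>a^2/b\ge1$ for $j=1,2$. So there are open inclusions
\[
U_{a,b}\times U_{a,b}\ \subset\ \Omega\ \subset\ U_{1,b}\times U_{1,b}.
\]
Thus \eqref{eqn:square} factors through $\rH^{2d+2}_c(\Omega,\cL\boxtimes\cL)$. This group vanishes by \eqref{eqn:weak} applied to $U'$, which is a contradiction. Hence $M_{1,\infty}=0$.

\emph{The case $\charac C=\ell$.} The claim is clear for $d=0$, so we need vanishing for $i>1$. Write $U=\cM(A)$ and $U\{g\}=\cM(B)$, and regard $\cL$ as a sheaf on $\Spec A$. Then $\cL\otimes_{\FF_\ell}\cO$ corresponds to a finite projective $A$-module $E$ with a Frobenius-semilinear endomorphism $\phi$. By the Artin--Schreier sequence and the affinoid comparison theorem, the cohomology of $\cL$ on $U$ and on $U\{g\}$ is computed by the complexes
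\[
E\xrightarrow{1-\phi}E\qquad\text{and}\qquad E_B\xrightarrow{1-\phi}E_B
\]
in degrees $0$ and $1$. For a Banach module norm on $E_B$ there is a constant $c$ with $\|\phi(m)\|\le c\|m\|^\ell$. So $\sum_{n\geq 0}\phi^n(m)$ converges for small $m$, and $(1-\phi)E_B$ is an open subgroup of $E_B$. The image of $E$ is dense in $E_B$. Hence restriction is surjective on $\rH^1$, which proves the claim.
\end{proof}

\subsection{Weakly constructible sheaves}\label{sec:wc}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Put $e=e_\ell(d)$. The class of $e$-Runge sheaves is closed under extensions and filtered colimits. A lisse $\ell$-power torsion sheaf on an affinoid is a successive extension of lisse $\FF_\ell$-sheaves. So it is $e$-Runge by Proposition~\ref{prop:lisse}.

Next let $\F$ be locally constant. An \'etale morphism is finite \'etale locally on its source and target. Hence every point has a connected affinoid neighborhood $W$ such that $\F$ becomes constant on a connected finite Galois cover of $W$, with group $G$ say. Then $\F|_W$ is given by a torsion $G$-module, which is the union of its finite submodules. So $\F|_W$ is a filtered colimit of lisse sheaves, and $\F$ is $e$-Runge by Theorem~\ref{thm:local}.

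For a stratified sheaf, apply this to each analytic space $T_j\sm T_{j-1}$, and use Lemma~\ref{lem:zariski} inductively. The general case follows by taking filtered colimits and applying Theorem~\ref{thm:local} once more.
\end{proof}

A weakly constructible sheaf is the direct sum of its primary parts, and these are weakly constructible. So Theorem~\ref{thm:pairs} has the following consequence.

\begin{cor}\label{cor:e}
On an analytic space of dimension $\le d$, a weakly constructible sheaf is $(d+1)$-Runge. It is $d$-Runge under the assumption on $C$ and $\F$ in Theorem~\ref{thm:main}(1), and $1$-Runge under that in Theorem~\ref{thm:main}(3).\qed
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:algebras}]
By the affinoid comparison theorem we may work with $\cM(A)$ and $\cM(B)$. Since $A\to B$ has dense image, $\cM(B)$ is a closed analytic subspace of a Weierstrass domain $V\subset\cM(A)$ \cite[\S7.3.4]{BGR}. Restriction from $\cM(A)$ to $V$ is surjective on $\rH^d$ by Corollary~\ref{cor:e}. The cokernel of restriction from $V$ to $\cM(B)$ embeds in $\rH^{d+1}(V,j_!j^*\F)$, where $j$ is the inclusion of $V\sm\cM(B)$. This group vanishes by the same corollary.
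\end{proof}

\section{Artin--Grothendieck vanishing on holomorphically convex spaces}

We now pass from Weierstrass pairs to the spaces of Definition~\ref{defn:convex}. In the first two subsections, $X$ is holomorphically convex with $q(X)\le q$, and $K\in D^+(|X|)$ is $e$-Runge.

\subsection{Analytic polyhedra}

A \emph{polyhedron} in $X$ is a compact subset $Q$ which is open in $X\{g\}$ for some $g\in\cO(X)^n$. It is an analytic domain and a compact good space. It need not be affinoid.

\begin{lemma}\label{lem:map}
For each polyhedron $Q$, there is $f\in\cO(X)^m$ such that all fibers of $f\colon Q\to\mathbf A^{m,\mathrm{an}}$ have dimension $\le q$.
\end{lemma}
\begin{proof}
Adding coordinates to $f$ does not increase the local dimension of the fibers. We may therefore replace $Q$ by one member $P$ of a finite affinoid cover. The set
\[
E_f=\{x\in P:\dim_x(f|_P)>q\}
\]
is Zariski-closed, by upper semicontinuity of the relative dimension \cite[Th.~4.9]{Duc07}. Choose $f$ so that $E_f$ is minimal. If $E_f$ is non-empty, it contains a point $x\in P(C)$. As $\cO(P)$ is noetherian, $L_x\cap P$ is the zero locus in $P$ of finitely many global functions vanishing at $x$. Adding these to $f$ removes $x$ from $E_f$, contrary to minimality.
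\end{proof}

\begin{lemma}\label{lem:polyhedra}
Let $Q$ be a polyhedron.
\begin{enumerate}
\item For any $g\in\cO(X)^n$ and $i>e+q$, we have $\rH^i_c(Q\sm X\{g\},K)=0$. In particular, $\rH^i(Q,K)=0$ for $i>e+q$.
\item For any polyhedron $Q'\subset Q$, the map $\rH^{e+q}(Q,K)\to\rH^{e+q}(Q',K)$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take $f$ as in Lemma~\ref{lem:map}. Then $(f,g)$ maps $Q$ to a closed polydisc $Y$ of large radius, with fibers of dimension $\le q$. The set $Q\cap X\{g\}$ is the preimage of a Weierstrass domain in $Y$. So the first claim follows from Theorem~\ref{thm:image}. For the second, take for $g$ a constant of absolute value $>1$.

(2) Suppose that $Q'$ is open in $X\{g\}$. By (1), restriction from $Q$ to $Q\cap X\{g\}$ is surjective on $\rH^{e+q}$. The subset $Q'$ is open and closed in $Q\cap X\{g\}$, so the further restriction to $Q'$ is surjective as well.
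\end{proof}

The next lemma is Cartan's classical exhaustion argument; compare \cite{MP}.

\begin{lemma}\label{lem:exhaust}
A compact subset $Z=\widehat Z$ has a basis of neighborhoods consisting of polyhedra. Every polyhedron $Q_0$ is the first term of a sequence of polyhedra $Q_n$ with union $X$ and with $Q_n$ in the interior of $Q_{n+1}$.
\end{lemma}
\begin{proof}
Let $W$ be a relatively compact open neighborhood of $Z$. For each $x\in\overline W\sm W$ there is $h\in\cO(X)$ with $|h|<1$ on $Z$ and $|h(x)|>1$. By compactness there is $g\in\cO(X)^n$ such that all $|g_j|<1$ on $Z$ and $X\{g\}$ does not meet $\overline W\sm W$. Then $W\cap X\{g\}$ is a polyhedron and a neighborhood of $Z$.

For the second claim, write $X$ as a union of compact sets $Z_n$. Take for $Q_{n+1}$ a polyhedral neighborhood of the hull of $Q_n\cup Z_n$.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}

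\begin{thm}\label{thm:global}
Let $Z=\widehat Z$ be a compact subset of $X$. Then $\rH^i(X,K)=\rH^i(Z,K)=0$ for $i>e+q$, and the map $\rH^{e+q}(X,K)\to\rH^{e+q}(Z,K)$ is surjective.
\end{thm}
\begin{proof}
Let $Q_0$ be any polyhedron, and extend it to a sequence $(Q_n)$ as in Lemma~\ref{lem:exhaust}. There are exact sequences
\begin{equation}\label{eqn:milnor}
0\to{\varprojlim_n}^1\,\rH^{i-1}(Q_n,K)\to\rH^i(X,K)\to\varprojlim_n\rH^i(Q_n,K)\to0 .
\end{equation}
By Lemma~\ref{lem:polyhedra}, the tower $\rH^i(Q_n,K)$ is zero for $i>e+q$ and has surjective transition maps for $i=e+q$. So $\rH^i(X,K)=0$ for $i>e+q$, and $\rH^{e+q}(X,K)\to\rH^{e+q}(Q_0,K)$ is surjective.

By Lemma~\ref{lem:exhaust}, $\rH^i(Z,K)$ is the filtered colimit of the groups $\rH^i(Q_0,K)$ over the polyhedral neighborhoods $Q_0$ of $Z$. The remaining claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
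By Corollary~\ref{cor:e}, the complex $K=\rR\pi_*\F$ is $e$-Runge, with $e=d$, $d+1$, and $1$ in the three respective cases. Apply Theorem~\ref{thm:global} and the long exact sequence of the pair $(X,Z)$.
\end{proof}

\subsection{Runge open subsets and locally Stein morphisms}\label{sec:finite}

Let $\cL$ be as in Corollary~\ref{cor:finite}. By Berkovich's finiteness theorem \cite[Th.~1.1.1]{Ber15}, its cohomology groups on any compact analytic domain are finite. So the $\varprojlim^1$ term in \eqref{eqn:milnor} vanishes for every exhaustion by compact analytic domains. Moreover, inverse limits of surjections between such groups remain surjective.

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
(1) Let $Q$ be a polyhedron in $X'$, open in $X'\{g\}$. Choose a compact neighborhood $N\subset X'$ of $Q$ with $N\cap X'\{g\}=Q$, and choose $g'_j\in\cO(X)$ with $|g_j-g'_j|<1$ on $N$. Then $N\cap X\{g'\}=Q$, so $Q$ is also a polyhedron in $X$. By the proof of Theorem~\ref{thm:global}, the profinite group $\rH^d(X,\cL)$ maps continuously onto $\rH^d(Q,\cL)$. Let $Q$ run through an exhaustion of $X'$. By compactness, $\rH^d(X,\cL)$ maps onto $\varprojlim_Q\rH^d(Q,\cL)=\rH^d(X',\cL)$.

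(2) By Theorem~\ref{thm:global} for $Y$, it suffices to show that $K=\rR f_*\rR\pi_*\cL$ is $d$-Runge. We check the hypothesis of Theorem~\ref{thm:local} at a point $y\in Y$. Let $W_0$ be an affinoid neighborhood of $y$ with Stein preimage. Let $W$ be a rational neighborhood of $y$ in $W_0$ that lies in the interior of $W_0$.

Let $(U,V)$ be a Weierstrass pair with $U$ rational in $W$. Then $U=\{|u_i|\le|u_0|\text{ for all }i\}$, with $u_0,\dots,u_m\in\cO(W_0)$ generating the unit ideal. After a small perturbation of its defining functions, $V=U\{g\}$ with $g_j\in\cO(W_0)[1/u_0]$. For $\rho>1$ in $\Gamma$, the sets
\[
U_\rho=\{|u_i|\le\rho|u_0|\text{ for all }i\}\subset W_0,\qquad V_\rho=U_\rho\cap\{|g_j|\le\rho\text{ for all }j\}
\]
form bases of neighborhoods of $U$ and $V$ in $Y$. Hence $\rH^i(U,K)\to\rH^i(V,K)$ is the colimit, as $\rho\to1$, of the maps
\begin{equation}\label{eqn:rho}
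\rH^i(f^{-1}U_\rho,\cL)\to\rH^i(f^{-1}V_\rho,\cL).
\end{equation}

The space $f^{-1}U_\rho$ is a closed, good analytic domain in a Stein space, so it is Stein. Let $(Q_n)$ be an exhaustion of it by polyhedra. Then \eqref{eqn:rho} is the inverse limit of the maps of finite groups $\rH^i(Q_n,\cL)\to\rH^i(Q_n\cap f^{-1}V_\rho,\cL)$. By Lemma~\ref{lem:polyhedra}(1), these groups vanish for $i>d$ and the maps are surjective for $i=d$. The same then holds for \eqref{eqn:rho}, and so $\rH^i_c(U\sm V,K)=0$ for $i>d$.
\end{proof}

\appendix

\section{Examples and counterexamples}\label{app}

\subsection{The hypotheses on the space}

Here $\ell$ is a prime invertible in $\cO_C$.

\begin{example}
For $0\le q\le d$, the compact space $X=\TT^{d-q}\times(\PP^1)^q$ has $q(X)=q$. The K\"unneth formula gives $\rH^{d+q}(X,\FF_\ell)\ne0$. So the bound in Theorem~\ref{thm:main}(1) is sharp.
\end{example}

\begin{example}
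The domain $X=\{\max(|z|,|w|)=1\}\subset\DD^2$ is compact, and functions separate its points. Its complement is the open bidisc, whose group $\rH^4_c$ is non-zero. Hence $\rH^3(X,\FF_\ell)\neq0$. So Theorem~\ref{thm:main} fails for spaces that are not good.
\end{example}

Non-affinoid compact Stein spaces were discovered by Liu \cite{Liu}. Here is an example of that kind which is visibly good.

\begin{example}\label{ex:liu}
Suppose that there is $\zeta\in\cO_C^\times$ whose reduction is not a root of unity. Choose $\tau\in C$ with $0<|\tau|<1$, and $\epsilon<1$ in $\Gamma$. Put
\[
\widetilde Y=\{z\in\mathbf G_m^{\mathrm{an}}:|\tau^nz-1|\ge\epsilon\text{ for all }n\in\Z\},\qquad X=(\widetilde Y\times\DD)\big/\big((z,w)\sim(\tau z,\zeta w)\big).
\]
The curve $Y=\widetilde Y/\tau^\Z$ is a Tate curve minus an open disc, so it is affinoid. The space $X$ is a locally trivial disc bundle inside a line bundle on $Y$. Thus $X$ is compact and good, and $q(X)=0$.

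Let $a=\sum_ma_m(z)w^m$ be a function on $X$ with $|a|\le1$. Then $|a_m|\le 1$ and $a_m(z)=\zeta^ma_m(\tau z)$. The subset of $\widetilde Y$ where all the defining inequalities are strict is connected and without boundary, so $a_m$ has constant reduction on it. For $m>0$ this constant must be $0$. Hence every such $a$ has constant reduction on the fiber $\DD$ over a $C$-point of this subset. A closed immersion of affinoids induces a finite map on canonical reductions \cite[\S6.3.5]{BGR}. Therefore $X$ is not affinoid.
\end{example}

\subsection{Counterexamples in mixed characteristic}

Now let $C$ have mixed characteristic $(0,p)$, and identify $\mu_p$ with $\FF_p$. A related phenomenon was found by Colmez--Dospinescu--Nizio\l{} \cite[\S A.2]{CDN}: the open disc has non-zero $\rH^2$ with $\Z_p(1)$-coefficients when $C$ is not spherically complete. The examples below work for every $C$.

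\begin{proposition}
For all $0\le q<d$, there are a compact analytic space $X$ with $\dim X=d$ and $q(X)=q$, and a compact subset $Z=\widehat Z$, such that $\rH^{d+q+1}(X,Z;\FF_p)\ne0$.
\end{proposition}
\begin{proof}
First take $X=\DD$ and $Z=\{|z|\le r\}$, where $r\in\Gamma$ and $|p|<r<1$. On both discs, $\rH^1(-,\mu_p)$ is the group of units modulo $p$-th powers. The homomorphism $u\mapsto u'(0)/u(0)$ has absolute value $<1$ on units of $\DD$, and $<1/r$ on units of $Z$. So it has absolute value $<1$ on every product $uv^p$ with $u\in\cO(\DD)^\times$ and $v\in\cO(Z)^\times$. Its value on $1+z\in\cO(Z)^\times$ is $1$. Thus restriction is not surjective on $\rH^1$, and $\rH^2(X,Z;\FF_p)\ne0$.

By the projective bundle formula, cup product with $c_1(\cO(1))$ embeds $\rH^i(X,Z)$ in $\rH^{i+2}((X,Z)\times\PP^1)$. Cup product with the Kummer class of the coordinate embeds $\rH^i(X,Z)$ in $\rH^{i+1}((X,Z)\times\TT)$. Indeed, composing it with the Mayer--Vietoris boundary map for the two standard discs in $\PP^1$ gives the previous map up to sign. Multiplying the pair by $\TT^{d-q-1}\times(\PP^1)^q$ now gives the general case.
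\end{proof}

\begin{proposition}
There is a stratified sheaf $\F$ of $\FF_p$-vector spaces on a closed disc $U$ with $\rH^2(U,\F)\ne0$.
\end{proposition}
\begin{proof}
Let $\Delta=\{|z|<1\}$. The map $\lambda\colon\Delta\to\mathbf A^{1,\mathrm{an}}$, $z\mapsto\log(1+z)$, is an \'etale Galois covering with group $\mu_{p^\infty}$; see \cite{dJ}. Over any bounded disc it is a disjoint union of copies of one finite Galois cover. So $\lambda_!\mu_p$ is locally constant. Put $\epsilon=|p|^2$ and $U=\{|t|\ge\epsilon\}\cup\{\infty\}$. Let $\F$ be the restriction of $\lambda_!\mu_p$ to $U\sm\{\infty\}$, extended by zero.

The preimage of $\{|t|<\epsilon\}$ is the disjoint union of the discs $\Delta_\zeta=\{|z+1-\zeta|<\epsilon\}$ for $\zeta\in\mu_{p^\infty}$. For $r\in\Gamma$ with $\epsilon<r<1$, consider the affinoids
\[
A_r=\PP^1\sm\bigcup_{|\zeta-1|<r}\Delta_\zeta,\qquad E_r=\{|z|\ge r\}\cup\{\infty\}\subset A_r .
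\]
The open sets $A_r\sm E_r$ exhaust $\Delta\sm\bigcup_\zeta\Delta_\zeta$. Both affinoids have trivial Picard group, and $\rH^2(A_r,\mu_p)=0$ by Theorem~\ref{thm:GZ}. Hence
\[
\rH^2(U,\F)=\varinjlim_{r\to1}\rH^2_c(A_r\sm E_r,\mu_p)=\varinjlim_{r\to1}\coker\big(\cO(A_r)^\times/p\to\cO(E_r)^\times/p\big),
\]
where the transition maps are given by restriction of units.

For a unit $u$ on $E_r$, write $u=u(\infty)(1+\delta(u)z^{-1}+\cdots)$. Then $\delta\colon\cO(E_r)^\times\to\cO_C$ is a homomorphism. A unit on $A_r$ has the form
\[
c\,(1+h)\prod_\zeta(z+1-\zeta)^{n_\zeta},\qquad c\in C^\times,\quad \sum_\zeta n_\zeta=0,\quad h(\infty)=0,\quad \sup_{A_r}|h|<1;
\]
see \cite[Ch.~2]{FvdP}. The Mittag-Leffler decomposition of $h$ gives $|\delta(1+h)|<\epsilon$. So $\delta$ sends $\cO(A_r)^\times$ into $\Lambda=\Z[\mu_{p^\infty}]+p\cO_C$, and it induces a map $\rH^2(U,\F)\to\cO_C/\Lambda$.

Choose a prime $\ell>p$ and $a\in C$ with $a^\ell=p$. Then $|a|>|p|$, and $|a|$ is not in the value group of $\mathbf Q_p(\mu_{p^\infty})$. So $a\notin\Lambda$. For $r>|a|$, the unit $1+az^{-1}$ on $E_r$ therefore defines a non-zero class in $\rH^2(U,\F)$.
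\end{proof}

\begin{thebibliography}{SGA4}

\bibitem[AF]{AF} A.~Andreotti and T.~Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. 69 (1959).

\bibitem[AG]{AG} A.~Andreotti and H.~Grauert, \emph{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France 90 (1962).

\bibitem[AN]{AN} A.~Andreotti and R.~Narasimhan, \emph{A topological property of Runge pairs}, Ann. of Math. 76 (1962).

\bibitem[Ben]{Ben} O.~Benoist, \emph{On the Artin vanishing theorem for Stein spaces}, arXiv:2410.04291.

\bibitem[Ber93]{Ber93} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[Ber96]{Ber96} V.~Berkovich, \emph{Vanishing cycles for formal schemes. II}, Invent. Math. 125 (1996).

\bibitem[Ber15]{Ber15} V.~Berkovich, \emph{Finiteness theorems for vanishing cycles of formal schemes}, Israel J. Math. 210 (2015).

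\bibitem[BGR]{BGR} S.~Bosch, U.~G\"untzer, and R.~Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem[BM]{BM} B.~Bhatt and A.~Mathew, \emph{The arc-topology}, Duke Math. J. 170 (2021).

\bibitem[CDN]{CDN} P.~Colmez, G.~Dospinescu, and W.~Nizio\l, \emph{Cohomologie des courbes analytiques $p$-adiques}, arXiv:2101.06647.

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{\'Etale fundamental groups of non-Archimedean analytic spaces}, Compositio Math. 97 (1995).

\bibitem[Duc07]{Duc07} A.~Ducros, \emph{Variation de la dimension relative en g\'eom\'etrie analytique $p$-adique}, Compos. Math. 143 (2007).

\bibitem[Duc12]{Duc12} A.~Ducros, \emph{Espaces de Berkovich, polytopes, squelettes et th\'eorie des mod\`eles}, Confluentes Math. 4 (2012).

\bibitem[FvdP]{FvdP} J.~Fresnel and M.~van der Put, \emph{Rigid analytic geometry and its applications}, Birkh\"auser, 2004.

\bibitem[GM]{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

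\bibitem[GZ]{GZ} O.~Gabber and B.~Zavyalov, \emph{Algebraization techniques and rigid-analytic Artin--Grothendieck vanishing}, arXiv:2402.08741.

\bibitem[Ham]{Ham} H.~Hamm, \emph{Zum Homotopietyp $q$-vollst\"andiger R\"aume}, J. Reine Angew. Math. 364 (1986).

\bibitem[Han]{Han} D.~Hansen, \emph{Vanishing and comparison theorems in rigid analytic geometry}, Compos. Math. 156 (2020); earlier version arXiv:1708.07276.

\bibitem[Hub]{Hub} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[Liu]{Liu} Q.~Liu, \emph{Sur les espaces de Stein quasi-compacts en g\'eom\'etrie rigide}, T\^ohoku Math. J. 42 (1990).

\bibitem[MP]{MP} M.~Maculan and J.~Poineau, \emph{Notions of Stein spaces in non-Archimedean geometry}, J. Algebraic Geom. 30 (2021).

\bibitem[Sch]{Sch} P.~Scholze, \emph{Artin vanishing for Stein manifolds and restriction maps}, MathOverflow question 403029 (2021).

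\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck, and J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3, Lecture Notes in Math. 305, Springer, 1973.

\bibitem[Tem]{Tem} M.~Temkin, \emph{On local properties of non-Archimedean analytic spaces}, Math. Ann. 318 (2000).

\bibitem[Zho]{Zho} T.~Zhou, \emph{Vanishing cycles for Zariski-constructible sheaves on rigid analytic varieties}, arXiv:2504.16365.

\end{thebibliography}
\end{document}
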